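\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\begin{center}
{\Large\bf Fourier's law for coupled anharmonic oscillators\\[1mm] with a weak conservative noise}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider pinned quartic oscillators on the lattice $\Z_{2N}^d$, $d\ge3$, with Langevin baths of temperatures $T_1$ and $T_2$ on two hyperplanes. In the bulk, the Hamiltonian dynamics is perturbed by an arbitrarily weak local noise which acts only on the momenta and conserves the energy. We prove that the stationary state is unique and that, as $N\to\infty$, it is a local equilibrium state obeying Fourier's law, with the temperature dependent conductivity given by the Green--Kubo formula. We also derive the nonlinear heat equation on the time scale $N^2$. No closure is made, and neither the anharmonicity nor $T_1-T_2$ has to be small.
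\end{abstract}

\section{Introduction}

When two faces of a solid are held at different temperatures, the heat current $J$ and the local temperature $T$ are found to satisfy Fourier's law
\begin{equation}\label{fourier}
J=-\kappa(T)\nabla T ,
\end{equation}
with a \emph{conductivity} $\kappa$ that depends on the material and on the temperature. To derive (\ref{fourier}) means to start from a microscopic model of the solid, to define $J$ and $T$ as averages in its stationary state, and to prove the relation for a large system \cite{BLR}. One also expects $\kappa$ to be given by an equilibrium time correlation, the Green--Kubo formula.

The standard model is a lattice of oscillators coupled to heat baths at its boundary. If the forces are harmonic, (\ref{fourier}) is false \cite{RLL}. If they are anharmonic, the equations for the correlation functions do not close. Bricmont and Kupiainen \cite{BK} treated the three dimensional lattice with a weak quartic pinning by discarding the connected six-point function. They proved Fourier's law for the truncated equations when $T_1-T_2$ is small. As they stress, the truncation is uncontrolled.

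Another approach keeps all the correlations, and models the chaos of the dynamics by a noise that conserves the energy. It goes back to the purely stochastic model of \cite{KMP}. For \emph{harmonic} forces the two-point functions still obey closed equations. This has led to Fourier's law \cite{BO1} and to the heat equation \cite{Be,KOS}, also with a deterministic chaotic force in place of the noise \cite{CLO}.

Much less is known for \emph{anharmonic} forces. There are existence results and bounds for Green--Kubo integrals \cite{BBO,BO2,BLLO}, and a weak coupling limit \cite{LO}. Olla and Sasada \cite{OS} proved that equilibrium energy fluctuations diffuse in a class of chains, with a noise that also moves the positions. None of these works gives (\ref{fourier}) or the nonlinear heat equation, and \cite{KOS} describes the diffusive limit as open. There are three obstacles. The current is not a gradient. A noise on the momenta has neither the spectral gap nor the sector condition required by Varadhan's method \cite{V} for such currents. Finally, entropy bounds do not control large energies.

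In this paper we prove (\ref{fourier}), local equilibrium and the nonlinear heat equation for the quartic crystal in dimension $d\ge3$, with a noise on the momenta of any strength $\ep>0$. The geometry is that of \cite{BK}, except that the transverse directions are periodic. We take nearest neighbour harmonic couplings. The noise is the exchange of kinetic energy of \cite{BO1}, together with velocity flips whose rate grows at high energy. We prove nothing about $\ep=0$ or about $d=1,2$.

Several ideas are borrowed. The approximate decomposition of the current is Varadhan's \cite{V}. Local equilibrium is obtained as in \cite{GPV,FFL}. The entropy is computed relative to a local Gibbs state as in \cite{BLLO,BO2}, and the use of an $H^{-1}$ norm to gain a moment is familiar from gradient systems. Parity under time reversal was used in \cite{BO2} to show that the Green--Kubo limit exists. Recovering the positions from the momenta by an elliptic problem and Bochner's formula is the basic step of $L^2$ hypocoercivity \cite{DMS}. Caccioppoli inequalities with conditional expectations as cutoffs appear, for reversible particle systems, in \cite{GGM}. The main new steps are a Liouville theorem that replaces the sector condition, and a moment bound that holds in the stationary state uniformly in $N$.

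The paper is organized as follows. Section 2 defines the model, Section 3 states the Theorem, and Section 4 explains the argument. In Section 5 we bound the entropy production and the second moment of the energy. Section 6 solves the linear problem, which is to decompose the current at a fixed temperature. Section 7 establishes local equilibrium, and Section 8 proves the Theorem. Two estimates needed in Section 6 are proved in the Appendices.

\section{Lattice dynamics with bulk and boundary noise}

Let $d\ge3$, $N\ge2$ and $\Lambda=\Z_{2N}^d$. We write $\hat\al$ for the unit vector in the direction $\al$, and $x\sim y$ for neighbours. A bond is a pair $(x,x+\hat\al)$. For $m,\lambda>0$ the Hamiltonian is
\begin{equation}
H=\sum_x e_x,\qquad e_x=\frac{p_x^2}2+\frac{m^2}2q_x^2+\frac\lambda4q_x^4+\frac14\sum_{y\sim x}(q_x-q_y)^2 .
\end{equation}
Put $U_x=\p H/\p q_x$. The Liouville operator is $A=\sum_xA_x$, with $A_x=p_x\p_{q_x}-U_x\p_{p_x}$.

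The baths act on the set $\Gamma=\{x_1=0\}\cup\{x_1=N\}$. Let $T_x=T_1$ on the first hyperplane and $T_x=T_2$ on the second. The generator of the dynamics is
\begin{equation}
L=L_0+B,\qquad L_0=A+\ep S,\qquad B=\gamma\sum_{x\in\Gamma}(T_x\p_{p_x}^2-p_x\p_{p_x}),
\end{equation}
where $\ep,\gamma>0$ and
\begin{equation}
Sf=\sum_{\text{bonds }(x,y)}R_{xy}^2f+\sum_xr_x\,(f^x-f),\qquad R_{xy}=p_x\p_{p_y}-p_y\p_{p_x}.
\end{equation}
Here $f^x$ is $f$ with $p_x$ replaced by $-p_x$. Both parts of $S$ conserve $H$ and leave the positions unchanged. The flip rate is $r_x=r(q_x,p_x)$, where $r$ is smooth, strictly positive and even in $p$. We assume that, outside some compact set,
\begin{equation}\label{rate}
r_x=\text{const}\cdot b_x^{3/2},\qquad b_x:=1+p_x^2+q_x^4 .
\end{equation}
Since $LH^k\le C_{k,N}(1+H^k)$, the process does not explode and finite moments stay finite.

Let the index $a$ run over bonds and sites. For a bond $a=(x,y)$ put $D_a=R_{xy}$ and $D_a^*=-R_{xy}$. For a site put
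\[
D_xf=(r_x/2)^{1/2}(f-f^x),\qquad D_x^*\xi=(2r_x)^{1/2}\xi ,
\]
where $D_x^*$ is applied \emph{only to functions odd in $p_x$}. Then $S=-\sum_aD_a^*D_a$. If $O$ is an orthogonal transformation of $(p_x,p_y)$, for instance their exchange, the Poincar\'e inequality on the circle gives
\begin{equation}\label{circle}
\|f\circ O-f\|\le2\|R_{xy}f\|
\end{equation}
in $L^2$ of any rotation invariant measure.

Local functions depend on finitely many variables. We denote translations by $\tau_x$ and set $\nabla_\al g=\tau_{\hat\al}g-g$. A local function has \emph{degree} $s$ if it is bounded by a finite sum $C\sum_yb_y^s$. Smooth local functions are always assumed to have polynomially bounded derivatives. The constants $c,C>0$ may change from line to line and do not depend on $N$.

We use the following standard consequences of the uniform convexity of $H$ \cite{BL,HS}. A probability measure $e^{-V}dq$ with $V$ strictly convex satisfies the Brascamp--Lieb inequality $\operatorname{Var}f\le\E[\nabla f\cdot(\nabla^2V)^{-1}\nabla f]$. For each $T>0$ there is exactly one translation invariant Gibbs state $\mu_T$ on $\Z^d$ with finite second moments. It is the limit of the periodic Gibbs states and it is mixing. Covariances of smooth local functions decay exponentially, uniformly in the volume and locally uniformly in $T$. Writing $\la\cdot\ra_T$ for the expectation in $\mu_T$, we have
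\begin{equation}\label{dT}
\frac{d}{dT}\la f\ra_T=T^{-2}\sum_x\la f;e_x\ra_T .
\end{equation}
The mean energy $e(T)=\la e_0\ra_T$ is strictly increasing. Integration by parts gives $3T/4\le e(T)\le T$ and $\la e_0^k\ra_T\le C_kT^k$. We let $\mu_0$ be the point mass at $q=p=0$.

\section{The heat current and the main result}

Energy is locally conserved: $L_0e_x=-\sum_{y\sim x}J_{xy}$, where
\begin{equation}
J_{xy}=j_{xy}+\ep(p_x^2-p_y^2),\qquad j_{xy}=\tfrac12(p_x+p_y)(q_x-q_y).
\end{equation}
Let $\mathbf j_\al=\sum_{x\in\Lambda}j_{x,x+\hat\al}$. The Green--Kubo conductivity is
\begin{equation}\label{GK}
\kappa(T)=\ep+\frac1{T^2}\lim_{\nu\to0,\,N\to\infty}\frac1{|\Lambda|}\big\la\mathbf j_1\,(\nu-L_0)^{-1}\mathbf j_1\big\ra_{\Lambda,T},
\end{equation}
where the expectation is in the Gibbs state on $\Lambda$. Set $\Phi(T)=\int_0^T\kappa$.

The macroscopic position is $u=x/N\in(\R/2\Z)^d$, with $|u_1|\le1$. Let $\Omega$ be the union of the two slabs $0<|u_1|<1$. The stationary profile $\bar T$ is defined by
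\begin{equation}
\Phi(\bar T(u))=(1-|u_1|)\,\Phi(T_1)+|u_1|\,\Phi(T_2).
\end{equation}
It is the time independent solution of the heat equation
\begin{equation}\label{heat}
\p_te(T)=\nabla\cdot(\kappa(T)\nabla T)\ \text{ in }\Omega,\qquad T|_{u_1=0}=T_1,\quad T|_{|u_1|=1}=T_2 .
\end{equation}
To define weak solutions, let $\psi_k$ be the orthonormal Dirichlet eigenfunctions of $-\Delta$ on $\Omega$, with eigenvalues $\omega_k$. A weak solution is a function $T$, square integrable on bounded time intervals, such that
\begin{equation}\label{weak}
\frac d{dt}\int\psi_k\,e(T)=-\omega_k\int\psi_k\,\big(\Phi(T)-\Phi(\bar T)\big)\quad\text{for all }k.
\end{equation}
When $c\le\kappa\le C$, there is exactly one for each nonnegative initial condition in $L^2$, by monotonicity in $H^{-1}$ \cite{Br}.

\begin{theorem}
Let $d\ge3$, and let $m,\lambda,\ep,\gamma,T_1,T_2$ be any positive numbers.

\smallskip\noindent
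{\rm(a)} The limit (\ref{GK}) exists for every $T>0$. The function $\kappa$ is continuous and $\ep<\kappa(T)\le C$.

\smallskip\noindent
{\rm(b)} For every $N$ there is a unique stationary state. In this state, as $N\to\infty$ and uniformly in $x$ with $0\le x_1<N$,
\begin{equation}\label{main}
\E\,p_x^2-\bar T(x/N)\to0,\qquad N\,\E J_{x,x+\hat1}\to-\kappa(\bar T)\,\p_1\bar T=\int_{T_2}^{T_1}\kappa(T)\,dT .
\end{equation}
Moreover, for every continuous $\psi$ and every bounded continuous local $f$,
\begin{equation}\label{LTE}
N^{-d}\sum_x\psi(x/N)\,\tau_xf\to\int\psi(u)\la f\ra_{\bar T(u)}\,du\quad\text{in probability.}
\end{equation}

\smallskip\noindent
{\rm(c)} Start the process from densities $\rho_0=\rho_0^N$ with finite moments of all orders and
\begin{equation}\label{init}
\int\rho_0\log\rho_0\le CN^d,\qquad\E\sum_xe_x^3\le CN^d .
\end{equation}
Let $T(t,u)$ be a weak solution of (\ref{heat}) with $0\le T(0,\cdot)\in L^2$. Suppose that
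\[
N^{-d}\sum_x\psi(x/N)\,e_x(N^2t)\to\int\psi(u)\,e(T(t,u))\,du\quad\text{in probability}
\]
holds at $t=0$, for all continuous $\psi$ vanishing on $\p\Omega$. Then it holds at every $t>0$.
\end{theorem}

\noindent{\bf Remarks.} 1. The noise alone would give $\kappa=\ep$. The remainder $\kappa-\ep>0$ is the heat carried by the Hamiltonian forces, and it is this part that has to be identified.

2. The flip rate may be constant up to an arbitrarily high energy. Its growth (\ref{rate}) is needed for the bounds of Section 5. The essential use of $d\ge3$ is in the application of Lemma \ref{trace}. Our estimates are not uniform as $\ep\to0$.

\section{Heuristics}

In the stationary state the entropy production should be $O(N^{-2})$ per site. A function of the form $D_a^*\xi$ then has mean $O(N^{-1}\|\xi\|)$, while a function $L_0w$ has mean zero. Suppose that, for local functions $w$ and $g$,
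\[
j_{0,\hat1}+L_0w=\nabla_1g+D^*\xi\quad\text{with $\xi$ small.}
\]
By local equilibrium the mean of $\nabla_1g$ is close to $N^{-1}\p_1\la g\ra_{T(u)}$. This is Fourier's law, with $\kappa-\ep\approx-\frac d{dT}\la g\ra_T$.

By duality, an obstruction to such a decomposition is a translation invariant first order perturbation $u$ of $\mu_T$ which is stationary and yet produces entropy. We exclude it by an entropy balance. In a ball of radius $n$ the production is of order $n^d$, and it must leave through the surface. The Hamiltonian entropy flux is odd under $p\to-p$, so it is a product of the even and odd parts of $u$. The flips bound the odd part by $n^{d/2}$. The even part is $o(n^{d/2+1})$, because $u$ carries no temperature gradient. Averaging over $n$ concentric surfaces gives a flux $o(n^d)$. Hence no entropy is produced.

All of this requires moment bounds, and they come from the $H^{-1}$ norm of the energy profile. The exchange noise dissipates this norm at a rate comparable to $\sum_xe_xp_x^2$. The Hamiltonian current is controlled by the entropy production, with no loss at high energy thanks to (\ref{rate}). The entropy production is in turn bounded by the first moment of the energy, so the estimates close.

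\section{Entropy production and large energies}

For a probability density $\rho$ define, with norms in $L^2(dq\,dp)$,
\[
I(\rho)=\sum_a\|D_a\sqrt\rho\|^2+\sum_{x\in\Gamma}\Big\|\Big(\p_{p_x}+\frac{p_x}{2T_x}\Big)\sqrt\rho\Big\|^2 .
\]
This functional is convex and weakly lower semicontinuous. Integration by parts and the Schwarz inequality give
\begin{equation}\label{CS}
\Big|\E_\rho\sum_aD_a^*\xi_a\Big|\le2\,I(\rho)^{1/2}\Big(\sum_a\E_\rho\,\xi_a^2\Big)^{1/2}.
\end{equation}
The same bound holds if we include terms $(p_x/T_x-\p_{p_x})\xi$ with $x\in\Gamma$. The density $\rho_t$ at time $t$ satisfies
\begin{equation}\label{entropy}
\frac d{dt}\int\rho_t\log\rho_t\le-c\,I(\rho_t)+\gamma\sum_{x\in\Gamma}\frac{\E p_x^2-T_x}{T_x}.
\end{equation}
Such inequalities are meant in integrated form. The contributions of $A$, $S$ and $B$ to (\ref{entropy}) are classical, since $A$ preserves the Lebesgue measure and the other two are symmetric Markov generators. They add up by Trotter's formula and lower semicontinuity. See also \cite[Section 3]{BO2}.

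\begin{proposition}\label{apriori}
Under (\ref{init}), for all $t\ge0$,
\[
\E H(t)+\int_0^t\Big(I(\rho_s)+N^{-2}\,\E\sum_xb_x(s)^2\Big)ds\le C\,(N^d+tN^{d-2}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a modified energy.} We first share the energy of a bond differently between its ends. Let
\[
h(q,q')=\frac{qq'}2\,\frac{q^2-q'^2}{1+q^2+q'^2},\qquad\eta_x=C_0+e_x+\sum_{y\sim x}h(q_x,q_y).
\]
Since $\frac14(q-q')^2+h\ge-q^2$, we can choose $C_0$ so that $\eta_x\ge1+p_x^2/2+\lambda q_x^4/8$. Then $\sum\eta_x^s$ is comparable to $\sum b_x^s$ for $s=1,2$. As $h$ is antisymmetric, $\eta_x$ obeys the same conservation law as $e_x$, with $j_{xy}$ replaced by
\[
\tilde\jmath_{xy}=j_{xy}-Ah(q_x,q_y)=p_xf(q_x,q_y)-p_yf(q_y,q_x),\qquad f=\tfrac12(q-q')-\p_qh .
\]
Writing $h=-\frac12qq'+\frac12qq'(1+2q^2)/(1+q^2+q'^2)$, we see that $|f(q,q')|\le C(1+|q|)$. Thus $p_xf(q_x,q_y)=D_x^*\xi$ with $\xi$ \emph{bounded}. By (\ref{CS}), for functions $z_{xy}$ that are even in each momentum,
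\begin{equation}\label{cur}
\Big|\E\sum_{(x,y)}z_{xy}\,\tilde\jmath_{xy}\Big|\le C\,I^{1/2}\Big(\E\sum_{(x,y)}z_{xy}^2\Big)^{1/2}.
\end{equation}

\emph{Step 2: the entropy.} Let $\beta_x$ be a smooth positive function of $x_1/N$ which equals $1/T_x$ on $\Gamma$. Put
\[
\mathcal H=\int\rho_t\log\rho_t+\E\sum_x\beta_x\eta_x+C_1N^d .
\]
For large $C_1$ we have $\mathcal H\ge c\,\E\sum\eta_x$. In $d\mathcal H/dt$, the action of $B$ on $\sum\beta_x\eta_x$ cancels the last term of (\ref{entropy}). The noise contributes $\ep\,\E\sum(\Delta\beta)_xp_x^2$. By (\ref{cur}), the contribution of $A$ is at most $C(IN^{d-2})^{1/2}$. Hence
\begin{equation}\label{dH}
\frac{d\mathcal H}{dt}\le-cI+CN^{-2}\,\E\sum_xb_x .
\end{equation}

\emph{Step 3: the $H^{-1}$ norm.} Let $\sigma=\min(1,2\gamma/9\ep)$, $G=(\sigma1_\Gamma-\Delta)^{-1}$ and $v=G\eta$. The matrix $G$ has nonnegative entries, $G(x,x)\ge1/(2d+1)$ and $\|G\|\le CN^2$. Define
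\[
Q=\frac12(\eta,G\eta)-\frac1{6d}\sum_x\eta_x^2,\qquad\tilde v_x=\frac{\p Q}{\p\eta_x}=v_x-\frac{\eta_x}{3d}\ge\frac29v_x .
\]
In particular $Q=\frac12(\eta,\tilde v)\ge c\sum\eta_x^2$.

We have $R_{xy}\eta=p_xp_y(\delta_y-\delta_x)$. The number $(\delta_x-\delta_y,G(\delta_x-\delta_y))$ is at most the effective resistance of a bond of the torus. By Foster's identity and symmetry, this resistance equals $(|\Lambda|-1)/(d|\Lambda|)<1/d$. Therefore
\[
S\,\tfrac12(\eta,G\eta)\le-\sum_x\eta_xp_x^2+\sigma\sum_{x\in\Gamma}v_xp_x^2+\frac1d\sum_{(x,y)}p_x^2p_y^2 .
\]
Since $\eta_x\ge p_x^2/2$,
\[
R_{xy}^2(\eta_x^2+\eta_y^2)=-2(\eta_x-\eta_y)(p_x^2-p_y^2)+4p_x^2p_y^2\ge-2(\eta_xp_x^2+\eta_yp_y^2)+6p_x^2p_y^2 .
\]
It follows that $SQ\le-\frac13\sum\eta_xp_x^2+\sigma\sum_\Gamma v_xp_x^2$. Next, $G(x,x)\le1/\sigma$ on $\Gamma$, so
\[
BQ\le\gamma\sum_{x\in\Gamma}\tilde v_x(T_x-p_x^2)+C\sum_xp_x^2 .
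\]
Using $\sigma\sum_\Gamma v_x=\sum_x\eta_x$ and the choice of $\sigma$, we obtain
\begin{equation}\label{SQ}
(\ep S+B)Q\le-\frac\ep3\sum_x\eta_xp_x^2+C\sum_x\eta_x .
\end{equation}
Finally, $AQ=\sum_{(x,y)}(\tilde v_y-\tilde v_x)\tilde\jmath_{xy}$ and $\sum(\tilde v_y-\tilde v_x)^2\le CN^2\sum\eta_x^2$. By (\ref{cur}),
\begin{equation}\label{AQ}
|\E AQ|\le CN\,I^{1/2}\Big(\E\sum_xb_x^2\Big)^{1/2}.
\end{equation}

\emph{Step 4: a virial.} The bound (\ref{SQ}) does not control the potential energy. Let $V_x=\frac\ep6q_x^{12}+Y_x$, with $Y_x=p_xq_x^{11}/r_x$. The flips applied to $Y_x$ give $-2\ep p_xq_x^{11}$, which cancels $A(\frac\ep6q_x^{12})$. By (\ref{rate}),
\[
|p_x\p_{q_x}Y_x|\le Cb_xp_x^2,\qquad-\lambda q_x^3\,\p_{p_x}Y_x\le-\lambda q_x^{14}/r_x+Cb_xp_x^2+C .
\]
The other terms of $LV_x$ come from the harmonic force, the rotations and the baths. They have degree $7/4$, as does $Y_x$. Since $b_x^2\le C(1+b_xp_x^2+q_x^{14}/r_x)$, we get
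\[
L\sum_xV_x\le\sum_x(-c\,b_x^2+C\eta_xp_x^2+C).
\]
For small $\delta$ the function $W=Q+\delta\sum V_x$ is nonnegative. By (\ref{SQ}) and (\ref{AQ}),
\[
\frac d{dt}\E W\le-c\,\E\sum_xb_x^2+CN^2I+CN^d .
\]
Combining this with (\ref{dH}) gives, for small $\delta'$,
\[
\frac d{dt}\big(\mathcal H+\delta'N^{-2}\,\E W\big)\le-c\Big(I+N^{-2}\,\E\sum_xb_x^2\Big)+CN^{d-2}.
\]
At $t=0$ the quantity being differentiated is at most $CN^d$, by (\ref{init}).
\end{proof}

\begin{proposition}\label{ness}
There is a unique stationary state. It satisfies $I\le CN^{d-2}$ and $\E\sum_xb_x^2\le CN^d$.
\end{proposition}

\begin{proof}
Commutators of the fields $\p_{p_x}$, $x\in\Gamma$, with the $R_{xy}$ give all the $\p_{p_y}$. One more commutator, with the drift, gives all the $\p_{q_y}$. By H\"ormander's theorem the diffusion between two flips has a transition density. Hence so does the process, and every stationary state has a density.

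Start from a product Gaussian measure. By Proposition \ref{apriori} the time averages of $\rho_t$ are tight. Their limit points are stationary and obey the two bounds.

Suppose that $\mu$ and $\mu'$ are distinct ergodic stationary states. Let $Z$ be the set of initial points from which time averages converge almost surely to $\mu$. It is absorbing, $\mu(Z)=1$ and $\mu'(Z)=0$. So $Z$ and its complement both have positive Lebesgue measure. Now change the friction at $x\in\Gamma$ from $\gamma$ to $\gamma T_x$, keeping the noise. By Girsanov's theorem $Z$ is still absorbing. The new process preserves $e^{-H}dq\,dp$, hence also $1_Ze^{-H}dq\,dp$. Its entropy inequality shows that $1_Z$ is annihilated by all the $R_{xy}$ and by $\p_{p_x}$ for $x\in\Gamma$. Thus $1_Z$ depends only on $q$. Stationarity then gives $p\cdot\nabla_q1_Z=0$, so $1_Z$ is constant, a contradiction.
\end{proof}

\section{The linear problem}

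In this section we work on $\Z^d$, without baths, and write $j=j_{0,\hat1}$. We use three classes of smooth local functions, which we call \emph{admissible}:
\begin{itemize}
\item $w$ is a finite sum of compactly supported functions of variables $(q_{K'},p_K)$, with $K\subset K'$ finite;
\item $g$ has degree $3/2$;
\item $\xi_a$ has degree $1/2$, and $D_a^*\xi_a$ has degree $3/2$.
\end{itemize}
Note that $D_aw$ is an admissible $\xi_a$. Let $\mathcal A$ consist of the site $0$ and the $d$ bonds $(0,\hat\al)$. A \emph{decomposition} is a pointwise identity between admissible functions
\begin{equation}\label{dec}
j+L_0w=\sum_\al\nabla_\al g_\al+\sum_{a\in\mathcal A}D_a^*\xi_a .
\end{equation}
It does not involve the temperature. We measure its error by $\|\xi\|_T^2=\sum_{a\in\mathcal A}\la\xi_a^2\ra_T$, and we put $\bar g_\al(T)=\la g_\al\ra_T$. The \emph{trivial decomposition} is
\begin{equation}\label{triv}
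j=\nabla_1\big[\tfrac12p_0(q_{-\hat1}-q_0)\big]+D_0^*\xi^0,\qquad\xi^0=\frac{p_0(q_{-\hat1}-q_{\hat1})}{\sqrt{8r_0}},\qquad\|\xi^0\|_T\le CT .
\end{equation}

\begin{proposition}\label{FD}
For all $T>0$ and $\delta>0$ there is a decomposition with $\|\xi\|_T<\delta$.
\end{proposition}

\begin{proposition}\label{cond}
Part (a) of the Theorem holds. Moreover, for every decomposition and every $T>0$,
\begin{equation}\label{slope}
\big|\bar g_\al'(T)+\delta_{\al1}(\kappa(T)-\ep)\big|\le C\,\|\xi\|_T/T ,
\end{equation}
where $C$ depends neither on $T$ nor on the decomposition.
\end{proposition}

\subsection{The conductivity}

We first deduce Proposition \ref{cond} from Proposition \ref{FD}. Apply the functional $f\mapsto\sum_xx_\al\la e_x;f\ra_T$ to (\ref{dec}). It vanishes on $j$ by parity, and on $Sw$ because $Se_x=\Delta p_x^2$. Using (\ref{dT}) for the gradient terms, we find
\begin{equation}\label{pair}
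-\sum_x\la j_{x,x+\hat\al}\,w\ra_T=T^2\bar g_\al'(T)+\la p_0p_{\hat\al}\,\xi_{(0,\hat\al)}\ra_T .
\end{equation}

Now work in $L^2$ of the Gibbs state on $\Lambda$. If $(\nu-L_0)v=\sum_aD_a^*\xi_a+\nu f$, taking the scalar product with $v$ gives
\begin{equation}\label{res}
\nu\|v\|^2+\ep\sum_a\|D_av\|^2\le\ep^{-1}\sum_a\|\xi_a\|^2+\nu\|f\|^2 .
\end{equation}
Let $W=\sum_x\tau_xw$, so that $\operatorname{Var}W\le C_{w,T}|\Lambda|$. Summing the translates of (\ref{dec}) shows that (\ref{res}) applies to $v=(\nu-L_0)^{-1}\mathbf j_1+f$, with $f=\la W\ra-W$. We bound $\la\mathbf j_\al v\ra$ by means of (\ref{triv}). Together with (\ref{pair}), this shows that $K_\al=|\Lambda|^{-1}\la\mathbf j_\al(\nu-L_0)^{-1}\mathbf j_1\ra$ satisfies
\[
\limsup_{\nu\to0,\,N\to\infty}|K_\al+T^2\bar g_\al'(T)|\le CT\,\|\xi\|_T .
\]
By reflection symmetry $K_\al=0$ for $\al\ne1$. By Proposition \ref{FD} the limit of $K_1$ exists, and (\ref{slope}) follows. Since $\bar g_1'$ and $\|\xi\|_T$ are continuous in $T$, so is $\kappa$. From (\ref{triv}) and (\ref{res}) we get $0\le K_1\le CT^2$.

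For the strict lower bound, let $W=\sum_xp_x(U_{x+\hat1}-U_{x-\hat1})$. Then
\[
\la\mathbf j_1W\ra=-T^2|\Lambda|,\qquad AW=3\lambda\sum_xp_xp_{x+\hat1}(q_{x+\hat1}^2-q_x^2),
\]
so $AW$ is a sum of terms $D_x^*\xi_x$. For $v=(\nu-L_0)^{-1}\mathbf j_1$, the left side of (\ref{res}) is at most $K_1|\Lambda|$. Hence, for $\nu\le 1$,
\[
T^2|\Lambda|=|\la v\,(\nu+A-\ep S)W\ra|\le C_TK_1^{1/2}|\Lambda| .
\]
This gives $\kappa>\ep$ and proves Proposition \ref{cond}.\qed

\subsection{A Liouville theorem}

We now prove Proposition \ref{FD}. Fix $T$. Scalar products and norms are those of $L^2(\mu_T)$, and constants may depend on $T$.

The families $\xi$ that occur in decompositions form an affine space $\xi^0+\mathcal N$, where $\mathcal N$ is defined by (\ref{dec}) with $j$ omitted. It suffices to show that $\mathcal N$ is dense in the Hilbert space of square integrable families $(\xi_a)_{a\in\mathcal A}$ with $\xi_0$ odd in $p_0$.

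Let $\Xi$ be orthogonal to $\mathcal N$. We must show that $\Xi=0$. Define $\Xi_a$ for all $a$ by translation. Then
\begin{equation}\label{phi}
\phi\Big(Aw+\sum_\al\nabla_\al g_\al+\sum_aD_a^*\xi_a\Big)=\sum_a\la\Xi_a,\ \ep D_aw+\xi_a\ra
\end{equation}
defines a linear functional on finite sums of admissible terms. Indeed, $Aw=L_0w+\ep\sum D_a^*D_aw$, and translating a term $D_a^*\xi_a$ only changes $g$. So, if the argument of $\phi$ vanishes, the right side is the scalar product of $\Xi$ with an element of $\mathcal N$.

Let $|x|=\sum_\al|x_\al|$ and $B_l=\{|x|\le l\}$. Let $\mathcal F_l$ be generated by the variables in $B_l$, and let $E_l$ be the conditional expectation on $\mathcal F_l$. In Appendix A we represent $\phi$ in a large ball by a function of controlled size.

\begin{proposition}\label{poinc}
For large $n$ there are $u\in L^2(\mathcal F_n)$ and $0\le\chi\le1$, with $\chi\to1$ in probability as $n\to\infty$, such that:
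\begin{itemize}
\item[\rm(i)] $D_au=E_n(\chi\Xi_a)$ for all $a\subset B_n$;
\item[\rm(ii)] $\big|\la u,Aw\ra-\ep\sum_a\la D_au,D_aw\ra\big|\le C\|w\|$ for all $l<n$ and $w\in C_c^\infty(\R^{2B_l})$;
\item[\rm(iii)] $\|u\|^2=o(n^{d+2})$.
\end{itemize}
\end{proposition}

We also need to control a derivative $\p_{p_x}$ that does not conserve the energy. The next lemma is proved in Appendix B.

\begin{lemma}\label{trace}
Let $p,P_1,P_2,P_3$ be independent centered Gaussians of variance $T$, and let $R_i=p\,\p_{P_i}-P_i\p_p$. For $f\in L^2$ put $\bar f=\E(f|p)$. Then
\[
\|\p_p\bar f\|\le C\Big(\sum_i\|R_if\|+\|f-\bar f\|\Big).
\]
\end{lemma}

Let $u^+$ and $u^-$ be the even and odd parts of $u$ under the reversal of all momenta. Set
\[
u_l^\pm=E_lu^\pm,\qquad\delta_l^\pm=\|u_{l+1}^\pm-u_l^\pm\|^2,\qquad u_l=E_lu,\qquad\delta_l=\delta_l^++\delta_l^- .
\]
Expand $u$ in the signs of the momenta. The odd part has no constant term, so $\|u^-\|^2\le\sum_x\|u-u^x\|^2$. Since $r\ge c$, (i) and (iii) give
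\begin{equation}\label{incr}
\sum_l\delta_l^-\le Cn^d,\qquad\sum_l\delta_l=o(n^{d+2}).
\end{equation}

Fix $l<n$. Because $d\ge3$, every $x$ with $|x|=l$ has a set $Y_x$ of three neighbours with $|y|=l+1$. Apply Lemma \ref{trace} to $f_x=\E(u^\pm|\mathcal F_l,p_{Y_x})$. The functions $f_x-u_l^\pm$ are projections of $u_{l+1}^\pm-u_l^\pm$ on subspaces that are orthogonal whenever the sets $Y_x$ are disjoint. Also $\|R_{xy}u^\pm\|\le C$, by (i). Hence
\begin{equation}\label{dp}
\sum_{|x|=l}\|\p_{p_x}u_l^\pm\|^2\le C\,(n^{d-1}+\delta_l^\pm).
\end{equation}

The marginal of $\mu_T$ on $B_l$ has a smooth density $e^{-H_l/T}$. Let $A^{(l)}$ be the Liouville operator of $H_l$. Its forces are $-E_lU_x$. The difference $\tilde U_x=U_x-E_lU_x$ vanishes for $|x|<l$. For $|x|=l$ it equals $-\sum(q_y-E_lq_y)$, where the sum runs over the neighbours outside $B_l$. For $w$ as in (ii),
\begin{equation}\label{split}
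\la u,Aw\ra=\la u_l,A^{(l)}w\ra-\sum_{|x|=l}\la F_x^++F_x^-,\p_{p_x}w\ra,\qquad F_x^\pm=E_l(\tilde U_xu^\pm).
\end{equation}
By the Brascamp--Lieb inequality, the conditional covariance matrix of the $\tilde U_x$ has bounded norm. Therefore
\begin{equation}\label{F}
\sum_{|x|=l}\|F_x^\pm\|^2\le C\,\delta_l^\pm .
\end{equation}

We now take $w=u_l$ in (ii) and (\ref{split}), so that the term with $A^{(l)}$ drops out by antisymmetry. To justify this, use $w=\chi_M\mathcal J^*\mathcal J(\chi_Mu_l)$, where $\mathcal J$ is a mollifier and $\chi_M$ is a cutoff function of $H_l/M$. The cutoff commutes with $A^{(l)}$ and with $D_a$ for $a\subset B_l$. As the mollifier is removed, Friedrichs' commutator lemma gives $\la u_l,A^{(l)}w\ra\to0$. It also gives $w\to\chi_M^2u_l$ in the graph norms of these $D_a$ and of the $\p_{p_x}$ with $|x|=l$. Then let $M\to\infty$, using $\p_{p_x}\chi_M=O(M^{-1/2})$.

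For a bond from $x\in B_l$ to $y\notin B_l$ we have $R_{xy}u_l=-p_y\p_{p_x}u_l$. Moreover, $\p_{p_x}$ reverses parity. We arrive at
\begin{align*}
\ep\sum_{a\subset B_l}\|D_au_l\|^2&\le\sum_{|x|=l}\Big(|\la F_x^+,\p_{p_x}u_l^-\ra|+|\la F_x^-,\p_{p_x}u_l^+\ra|+C\|\p_{p_x}u_l\|\Big)+C\|u\|\\
&\le C\,(n^{d-1}+\delta_l)^{1/2}(n^{d-1}+\delta_l^-)^{1/2}+C\|u\|,
\end{align*}
where we used (\ref{dp}) and (\ref{F}). Sum over $n/2\le l<n$. By (\ref{incr}), (iii) and the Schwarz inequality, the right side sums to $o(n^{d+1})$.

On the left side, $D_au_l=E_l(\chi\Xi_a)$. The functions $\Xi_a$ are translates of finitely many elements of $L^2$. Hence $\|D_au_l-\Xi_a\|\to0$, uniformly in $a\subset B_{n/4}$ and $l\ge n/2$. The left side therefore sums to at least $cn^{d+1}(\|\Xi\|^2-o(1))$. Thus $\Xi=0$, and Proposition \ref{FD} is proved.\qed

\section{Local equilibrium}

We treat parts (b) and (c) of the Theorem together. Fix $t>0$. Let $\E^N$ denote the expectation in which $s$ is uniform in $[0,t]$ and the configuration is that of the process at time $N^2s$. By Propositions \ref{apriori} and \ref{ness},
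\begin{equation}\label{bounds}
\E^N\sum_xb_x^2\le CN^d,\qquad\int_0^tI(\rho_{N^2s})\,ds\le CN^{d-2}.
\end{equation}
In particular, local functions of degree less than $2$ are uniformly integrable after averaging over $x$.

The random functions $e^N(u)=e_{\lfloor Nu\rfloor}$ are bounded in mean square, hence tight in $H^{-1}$. Along a subsequence, $(s,e^N)$ converges in law to a limit that we write $(s,e(\Theta))$. Here $\Theta(u)\ge0$ is a random temperature profile with $\E\int\Theta^2<\infty$. Limits in $N$ are taken along this subsequence.

\begin{lemma}\label{le}
Let $\psi$ be continuous and let $f$ be a continuous local function of degree less than $2$. Then $N^{-d}\sum_x\psi(x/N)\tau_xf$ converges in law, jointly with $(s,e^N)$, to $\int\psi\,\la f\ra_\Theta$.
\end{lemma}

\begin{proof}
Choose $x$ uniformly in $\Lambda$ and $y$ uniformly in the cube of side $\delta N$ around $0$. Consider the pair of configurations seen from $x$ and from $x+y$. Let $\nu$ be a limit point of their law as $N\to\infty$ and then $\delta\to0$. Each marginal of $\nu$ is translation invariant, and $b_0\in L^2$.

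By (\ref{circle}) and (\ref{bounds}), a rotation or an exchange of two neighbouring momenta changes $\sqrt\rho$ by $O(N^{-1})$ in root mean square. An exchange at distance $O(\delta N)$ is a product of $O(\delta N)$ such moves, and changes $\sqrt\rho$ by $O(\delta)$. So $\nu$ is invariant under all rotations of finitely many momenta, taken from either configuration. By Schoenberg's theorem there is a random $T\ge0$ such that, given $T$ and the positions, all these momenta are independent centered Gaussians of variance $T$.

Consider one of the marginals. For compactly supported smooth $F$, the space average of $\E^NL\tau_xF$ is $O(N^{-2})$. Hence $\int L_0F\,d\nu=0$, and then $\int AF\,d\nu=0$. After removing a cutoff, we may take $F=p_0\,g(q)\,\chi(T_l)$. Here $g$ and $\chi$ are test functions, and $T_l$ is the average of $p^2$ over a cube of side $l$. As $l\to\infty$, the ergodic theorem gives $T_l\to T$. It also shows that $AT_l$, which is the average of $-2p_yU_y$, tends to $0$ in $L^{8/5}$. Thus
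\[
\int(T\p_{q_0}g-U_0g)\,\chi(T)\,d\nu=0 .
\]
For $T>0$ these are the equations that define a Gibbs state. For $T=0$ they give $U_0=0$, and averaging $q_0U_0$ gives $q=0$. So, given $T$, each of the two configurations has the law $\mu_T$.

Let $f_x^l$ and $e_x^l$ be the averages over the cube of side $l$ around $x$. Define the continuous function $\hat f$ by $\hat f(e(T))=\la f\ra_T$. The ergodic theorem for $\mu_T$ now shows that the mean of
\[
|f_x^l-\hat f(e_x^l)|+|e_x^l-e_{x+y}^l|
\]
tends to zero as $N\to\infty$, $\delta\to0$ and $l\to\infty$, in this order. We may therefore replace $\tau_xf$ by $\hat f(e_x^{\delta N})$. The resulting sum is a continuous function of $e^N$ for the weak topology on balls of $L^2$. Let $N\to\infty$ and then $\delta\to0$.
\end{proof}

Since $\Theta$ may be random, we need test functions that depend on the profile. A \emph{test field} is a finite sum of terms
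\[
h=F(s,X_1,\dots,X_K)\,\psi(u),\qquad X_k=N^{-d}\sum_x\varphi_k(x/N)\,e_x .
\]
Here $\psi,\varphi_k\in C_c^\infty(\Omega)$, and $F$ is bounded with all its derivatives. We write $h_x$ for the value at $u=x/N$. In the limit, $X_k$ stands for $\int\varphi_k\,e(\Theta)$.

A test field is even in each momentum, and $|R_{xy}h|\le CN^{-d-1}|p_xp_y|$. It can therefore be moved inside $D_a^*$ with a negligible error. From (\ref{CS}), (\ref{bounds}) and Lemma \ref{le} we obtain, for finitely many test fields $h^i$ and admissible families $\xi^i$,
\begin{equation}\label{err}
\limsup_N\Big|N^{1-d}\,\E^N\sum_{i,x}h_x^i\,\tau_x\sum_{a\in\mathcal A}D_a^*\xi_a^i\Big|^2\le C\,\E\int\Big\|\sum_ih^i\xi^i\Big\|_\Theta^2\,du .
\end{equation}
The constant does not depend on the $h^i$, on the $\xi^i$, or on their number.

\begin{lemma}\label{reg}
Almost surely, $\nabla\Theta=\Theta Y$ in $\Omega$, where $\E\int|Y|^2<\infty$. In particular $\Theta\in W^{1,1}(\Omega)$. Its traces are $T_1$ on $u_1=0$ and $T_2$ on $|u_1|=1$.
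\end{lemma}

\begin{proof}
Let $f_M(p)=M(1-e^{-p^2/M})$. Integrating along a quarter circle gives
\[
f_M(p_y)-f_M(p_x)=R_{xy}\xi,\qquad|\xi|\le C\min(M,\,p_x^2+p_y^2).
\]
Apply (\ref{err}), sum by parts, and let $M\to\infty$. This gives $|\E\int\Theta\,\p_\al h|^2\le C\,\E\int h^2\Theta^2$. The first claim follows from the Riesz representation theorem.

Let $x_1=0$. We can write $f_1(p_x)-\la f_1\ra_{T_1}=(p_x/T_1-\p_{p_x})\xi$ with $\xi$ bounded. So $f_1(p_{x+l\hat1})-\la f_1\ra_{T_1}$ is a sum of $l+1$ terms to which (\ref{CS}) applies. For $F$ as above and $\psi$ smooth,
\[
\Big|N^{1-d}\,\E^NF\sum_{x_1=0}\psi(x/N)\big(f_1(p_{x+l\hat1})-\la f_1\ra_{T_1}\big)\Big|\le C(l/N)^{1/2}+o(1).
\]
Average over $1\le l\le\delta N$, use Lemma \ref{le}, and let $\delta\to0$. The trace of $\la f_1\ra_\Theta$ is thus $\la f_1\ra_{T_1}$. Since $\la f_1\ra_T$ is strictly increasing in $T$, the trace of $\Theta$ is $T_1$. The other three faces of $\Omega$ are treated in the same way.
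\end{proof}

\section{Proof of the Theorem}

\subsection{Fourier's law}

\begin{proposition}\label{FL}
For every test field $h$ and every $\al$,
\[
\lim_NN^{1-d}\,\E^N\sum_xh_x\,J_{x,x+\hat\al}=-\E\int h\,\kappa(\Theta)\,\p_\al\Theta\,du .
\]
\end{proposition}

\begin{proof}
By summation by parts and Lemma \ref{le}, the term $\ep(p_x^2-p_{x+\hat\al}^2)$ contributes $-\ep\,\E\int h\,\p_\al\Theta$. It remains to treat the Hamiltonian current. We take $\al=1$, since the results of Section 6 are invariant under permutations of the axes. Let $\ell(h)$ be the limit of $N^{1-d}\E^N\sum_xh_x\tau_xj$ along a fixed ultrafilter. We shall find a value that does not depend on the ultrafilter.

We first show that $L_0w$ does not contribute. Let $h=F\psi$ and $W=N^{-d}\sum_x\psi(x/N)\tau_xw$. For large $N$ the baths do not act on $F$ or $W$, so
\[
FL_0W=L(FW)-WL_0F-2\ep\sum_{(x,y)}R_{xy}F\,R_{xy}W .
\]
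Since $FW$ is bounded, $\E^NL(FW)=O(N^{-2})$. The last sum and $SF$ are $O(N^{-2})$ in $L^1$. The function $NAF$ is a bounded combination of space averages of currents. It tends to zero in $L^1$ by Lemma \ref{le}, because $\la j\ra_T=0$. Hence $N\,\E^NFL_0W\to0$.

Next, by Lemma \ref{le}, the term $\nabla_\al g_\al$ contributes
\[
-\E\int\p_\al h\ \bar g_\al(\Theta)=\E\int h\,\bar g_\al'(\Theta)\,\p_\al\Theta .
\]
To justify the chain rule, note that $|\bar g_\al'(T)|\le C(1+1/T)$ by (\ref{slope}). So $|\bar g_\al'(\Theta)\nabla\Theta|\le C(1+\Theta)|Y|$, which is integrable. One applies the chain rule to $\max(\Theta,\delta)$ and lets $\delta\to0$.

For finitely many decompositions and test fields, (\ref{err}) now gives
\begin{equation}\label{key}
\Big|\sum_i\Big(\ell(h^i)-\E\int h^i\sum_\al(\bar g_\al^i)'(\Theta)\,\p_\al\Theta\Big)\Big|^2\le C\,\E\int\Big\|\sum_ih^i\xi^i\Big\|_\Theta^2 .
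\end{equation}
For the trivial decomposition this reads $\ell(h)^2\le C\,\E\int h^2\Theta^2$. So $\ell(h)=\E\int h\,\Theta Z$ for some $Z$ with $\E\int Z^2<\infty$. The test fields form an algebra that generates the $\sigma$-field of $(s,\Theta,u)$. Hence (\ref{key}) extends to all bounded measurable $h^i$.

Let $\mathcal T\subset(0,\infty)$ be a compact interval and let $\delta>0$. By Proposition \ref{FD} and the continuity of $\|\xi\|_T$, we can split $\mathcal T$ into finitely many intervals $\mathcal T_i$, and find decompositions with $\|\xi^i\|_T\le\delta$ on $\mathcal T_i$. Take $h^i=h\,1_{\Theta\in\mathcal T_i}$ with $|h|\le1$. By (\ref{key}) and (\ref{slope}),
\[
\Big|\E\int h\,1_{\Theta\in\mathcal T}\,\big(\Theta Z+(\kappa(\Theta)-\ep)\,\p_1\Theta\big)\Big|\le C\delta+C\delta\,\E\int|Y| .
\]
Thus $\Theta Z=-(\kappa(\Theta)-\ep)\p_1\Theta$ where $\Theta>0$. Both sides vanish where $\Theta=0$.
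\end{proof}

\subsection{Solving the conservation law}

Let $F(s,X_1,\dots,X_K)$ be as in Section 7. Let $[F]$ be its mean at time $N^2t$ minus its mean at time $0$. Then $[F]=t\,\E^N(\p_sF+N^2LF)$. By (\ref{bounds}), the terms with second derivatives of $F$ are $O(N^{-d})$. In the other terms we may replace the difference quotients of $\varphi_k$ by derivatives, because space averages of the current tend to zero. Proposition \ref{FL} then yields
\begin{equation}\label{liou}
\lim_N\,[F]=t\,\E\Big(\p_sF-\sum_k\p_{X_k}F\int\nabla\varphi_k\cdot\nabla\Phi(\Theta)\Big).
\end{equation}

This identity remains true for $\varphi_k=\psi_k$, the Dirichlet eigenfunctions. Indeed, approximate $\psi_k$ uniformly by functions in $C_c^\infty(\Omega)$ whose gradients converge boundedly. The left side passes to the limit because $\E H\le CN^d$ at both times. The right side does so because $\E\int|\nabla\Theta|<\infty$. The function $\Phi(\bar T)$ is harmonic in $\Omega$ and, by Lemma \ref{reg}, has the same traces as $\Phi(\Theta)$. Hence
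\[
\int\nabla\psi_k\cdot\nabla\Phi(\Theta)=\omega_k\int\psi_k\,\big(\Phi(\Theta)-\Phi(\bar T)\big).
\]

Let $T(s,u)$ be the given weak solution in case (c), and let $T=\bar T$ in case (b). Put $X_k^*(s)=\int\psi_k\,e(T(s))$ and choose
\[
F=\frac{\Delta_K}{1+\Delta_K},\qquad\Delta_K=\sum_{k\le K}\omega_k^{-1}\big(X_k-X_k^*(s)\big)^2 .
\]
The functions $X_k^*$ are absolutely continuous, so this choice is allowed after smoothing in $s$. By (\ref{weak}), the right side of (\ref{liou}) equals
\begin{equation}\label{mono}
-2t\,\E\Big[(1+\Delta_K)^{-2}\sum_{k\le K}\int\psi_k\big(e(\Theta)-e(T)\big)\int\psi_k\big(\Phi(\Theta)-\Phi(T)\big)\Big].
\end{equation}
The left side of (\ref{liou}) is zero in case (b). In case (c) it is nonnegative, because the initial mean of $F$ tends to zero. Let $K\to\infty$. Dominated convergence applies, since $\E\int\Theta^2<\infty$, and gives
\[
\E\Big[(1+\Delta_\infty)^{-2}\int\big(e(\Theta)-e(T)\big)\big(\Phi(\Theta)-\Phi(T)\big)\Big]\le0 .
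\]
Both $e$ and $\Phi$ are strictly increasing. Hence $\Theta=T(s,\cdot)$ almost surely. In particular the limit does not depend on the subsequence.

It follows that (\ref{mono}) vanishes for every $K$. In case (c), (\ref{liou}) then shows that $X_k\to X_k^*(t)$ in probability at time $N^2t$. The span of the $\psi_k$ is uniformly dense in the continuous functions vanishing on $\p\Omega$, and $\E H\le CN^d$. This proves (c).

In case (b), Lemma \ref{le} gives (\ref{LTE}). By uniqueness, the stationary state is invariant under transverse translations. So $\E Le_x=0$ implies that $\E J_{x,x+\hat1}$ is the same for all $x$ with $0\le x_1<N$. Proposition \ref{FL} gives the limit of the current in (\ref{main}).

Finally, stationarity gives $\E j_{xy}=\E\tilde\jmath_{xy}$. Sum the definition of $J$ over $l$ consecutive layers and use (\ref{cur}). This gives
\[
\ep\,|\E p_x^2-\E p_{x+l\hat1}^2|\le Cl/N+C(l/N)^{1/2}.
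\]
The profiles $\E p_x^2$ are therefore equicontinuous in $x/N$. By Lemma \ref{le} they converge weakly to $\bar T$, so they converge uniformly. This completes the proof of the Theorem.\qed

\appendix

\section{A Poincar\'e inequality}

We prove Proposition \ref{poinc}. Expectations are in $\mu_T$. For a finite set $K$, let $\Pi_K$ be the average over all rotations of the momenta $p_K$.

\subsection{The momenta}

Let $\mathcal C$ be the class of smooth local functions that are bounded with all their derivatives. Let $K$ be connected, with $|K|\ge2$. Every rotation of $p_K$ is a product of a bounded number of nearest neighbour rotations, with angles that depend measurably on it. Integrating along these rotations, we write $f-\Pi_Kf=\sum_aD_a^*\xi_a$ for $f\in\mathcal C$, with $\xi_a\in\mathcal C$ and $\|\xi_a\|\le C_K\|f\|$. So there is $u_K\in L^2(\mu_T)$ such that
\begin{equation}\label{uK}
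\phi(f-\Pi_Kf)=\la u_K,f\ra\quad(f\in\mathcal C),\qquad\Pi_Ku_K=0 .
\end{equation}

\begin{lemma}\label{sub}
For $K=B_{2n}$ we have $\|u_K\|^2=o(n^{d+2})$.
\end{lemma}

\begin{proof}
For an orthogonal transformation $O$ of $p_K$, let $\beta_O=u_K\circ O-u_K$. Then $\la\beta_O,f\ra=\phi(f\circ O^{-1}-f)$. So $\beta_O$ does not depend on $K$ and is covariant under translations. Also $\beta_{OO'}=\beta_O\circ O'+\beta_{O'}$, and $\|\beta_O\|\le C$ if $O$ acts on a single bond.

Let $\pi_i$ exchange the momenta at $(i-1)\hat\al$ and $i\hat\al$. The map $O_l=\pi_l\cdots\pi_1$ carries $p_0$ to $l\hat\al$. Let $\sigma$ be $\pi_1$ followed by the shift that brings the site $\hat\al$ to the origin. Then
\[
\beta_{O_l}=\sum_{i<l}\beta_{\pi_1}\circ\sigma^i .
\]
The map $\sigma$ preserves $\mu_T$, fixes $p_0$, and is mixing on the other variables. By the mean ergodic theorem, $\beta_{O_l}/l\to\E(\beta_{\pi_1}|p_0)$. This limit is zero, because $\la\beta_{\pi_1},f(p_0)\ra=\phi(\nabla_\al f(p_0))=0$.

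For $x,y\in K$, at most $d$ such maps, or their inverses, carry $p_x$ to a neighbour of $y$ without moving $p_y$. Hence $\|\beta_O\|=o(n)$, uniformly over all rotations $O$ of a pair $(p_x,p_y)$. The spectral gap of Kac's walk on the sphere \cite{J} states that
\[
\|f-\Pi_Kf\|^2\le\frac C{|K|}\sum_{x\ne y\in K}\|f-\Pi_{\{x,y\}}f\|^2 .
\]
Applied to $u_K$, it gives $\|u_K\|^2\le C|K|\,o(n^2)$.
\end{proof}

\subsection{The positions}

From now on $K=B_{2n}$, $k=|K|$ and $\Pi=\Pi_K$. We write $q,p$ for the variables in $K$, and $\zeta$ for the positions in the layer $\p K=\{|y|=2n+1\}$. Let $U(q,\zeta)$ be the potential energy, minus its minimum over $q$. Let $q^*(\zeta)$ be the minimizer. Put
\[
E=\tfrac12|p|^2+U,\qquad\theta=|p|^2/k=2(E-U)/k,\qquad\chi=\chi_1(E/k)\,\chi_2(|\zeta|/k).
\]
Here $\chi_1\in C_c^\infty(0,\infty)$ equals $1$ near $e(T)$, $\chi_2\in C_c^\infty(\R)$ equals $1$ near $0$, and both take values in $[0,1]$. By the ergodic theorem, $\chi\to1$ in probability. We have $\p_{\zeta_y}U=-\sum_{x\sim y}(q_x-q_x^*)$. So, on the support of $\chi$,
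\begin{equation}\label{supp}
E\ge ck,\qquad\theta\le C,\qquad|q-q^*|^2+\sum_y|\p_{\zeta_y}U|^2\le Ck .
\end{equation}

Let $\mathcal V\subset L^2(\mathcal F_n)$ be spanned by the functions $Aw$, with $w\in C_c^\infty(\R^{2B_l})$ and $l<n$, and the functions $D_a^*\xi$, with $\xi\in C_c^\infty(\R^{2B_n})$ and $a\subset B_n$. Every $f\in\mathcal V$ has mean zero on each shell $\{E,\zeta\text{ fixed}\}$, for the microcanonical measure. Let $A_K=\sum_{x\in K}A_x$.

\begin{lemma}\label{shell}
For $f\in\mathcal V$ there is $w\in C_c^\infty$ of the variables $(q,p,\zeta)$ such that $h=\chi f-A_Kw$ satisfies $\Pi h=0$ and
\[
\|h\|^2+\sum_a\|D_aw\|^2+\sum_{y\in\p K}\|\p_{q_y}w\|^2\le C\|f\|^2 ,
\]
with $C$ independent of $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: the equation.} We regard rotation invariant functions as functions of $(q,E,\zeta)$. Let $\nabla$ be the gradient in $q$ at fixed $(E,\zeta)$. We look for $w=p\cdot v$ with $v=-\nabla\psi$. Then
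\begin{equation}\label{M}
A_Kw=-p\cdot(\nabla^2\psi)\,p+\nabla U\cdot\nabla\psi,\qquad\Pi A_Kw=\mathcal M\psi:=-\theta\Delta\psi+\nabla U\cdot\nabla\psi .
\end{equation}
We must solve $\mathcal M\psi=F:=\chi\Pi f$ on each shell.

On rotation invariant functions, $-k\mathcal M$ coincides with
\[
\sum_{x,y\in K}\big[(p_y\p_{q_x}-U_x\p_{p_y})^2+R_{xy}^2\big].
\]
These vector fields are tangent to the shell and preserve its measure. They span the tangent space where $p\ne0$. Together with their first commutators they span it where $p=0$, since $\nabla U\neq0$ there. The shell is compact and connected. By H\"ormander's theorem there is a unique smooth solution $\psi$ of mean zero, and it is rotation invariant. The subelliptic estimates are locally uniform in $(E,\zeta)$, so difference quotients show that $\psi$ is smooth in these parameters too. It vanishes on the shells where $\chi=0$. Thus $w\in C_c^\infty$.

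\emph{Step 2: estimates on a shell.} Let $\E_*$ be the expectation on a shell in the support of $\chi$. The density of $q$ is proportional to $\theta^{k/2-1}$. The operator $-\mathcal M/\theta$ is the weighted Laplacian of the measure $\theta^{k/2}dq$. The potential $-\frac k2\log\theta$ has Hessian at least $m^2/\theta$, so Bochner's formula gives
\begin{equation}\label{boch}
\E_*\big(\theta|\nabla v|^2+m^2|v|^2\big)\le\E_*(F^2/\theta).
\end{equation}
There are no boundary terms, since $\psi$ is smooth up to $\theta=0$.

For $g$ of mean zero we also have
\begin{equation}\label{hardy}
\E_*(g^2/\theta)\le C\,\E_*(\theta|\nabla g|^2).
\end{equation}
Indeed, the Brascamp--Lieb inequality bounds $\E_*g^2$ by the right side. Integrate the divergence of $(q-q^*)g^2\theta^{k/2-1}$, and use $(q-q^*)\cdot\nabla U\ge U=E-k\theta/2$. This gives
\[
(1-2/k)\,\E_*\big[g^2(E/\theta-k/2)\big]\le k\,\E_*g^2+2\,\E_*\big(|q-q^*|\,|g|\,|\nabla g|\big),
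\]
and (\ref{hardy}) follows from (\ref{supp}). Since $\E_*(g\mathcal Mg)=\E_*(\theta|\nabla g|^2)$, we deduce, for all smooth $g$,
\begin{equation}\label{inv}
\E_*(\theta|\nabla g|^2)\le C\,\E_*\big(\theta(\mathcal Mg)^2\big).
\end{equation}

The function $f$ does not depend on the momenta in $K\setminus B_n$, and there are at least $k/2$ of them. Hence $\E(f^2/\theta)\le C\|f\|^2$, and (\ref{boch}) gives
\begin{equation}\label{v}
\E\big(\theta|\nabla v|^2+|v|^2\big)\le C\|f\|^2 .
\end{equation}
The variance of $p\cdot(\nabla^2\psi)p$ on the sphere is at most $2\theta^2|\nabla v|^2$. This bounds $\|h\|$.

\emph{Step 3: derivatives across the shells.} Let a prime denote the derivative, at fixed $q$, with respect to one of the parameters $E/\sqrt k$ and $\zeta_y$. Let $\sum'$ be the sum over these parameters. Differentiating the equation gives
\[
\mathcal M\psi'=F'+\theta'\Delta\psi-\nabla U'\cdot\nabla\psi .
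\]
By (\ref{supp}), $\sum'(|\theta'|^2+|\chi'|^2)\le C/k$. Also $|\Delta\psi|^2\le k|\nabla v|^2$ and $\sum'|\nabla U'\cdot\nabla\psi|^2\le C|v|^2$.

It remains to bound $F'$. The function $\Pi f$ depends only on $q$ and $\theta$. Let $k_0=|K\setminus B_n|$. Given $\theta$, the density of $p_{B_n}$ is proportional to $(k\theta-|p_{B_n}|^2)_+^{k_0/2-1}\,\theta^{1-k/2}$. Its logarithmic derivative in $\theta$ is
\[
\theta^{-1}\big[(k_0/2-1)X^{-1}-(k/2-1)\big],
\]
where $X$ has the Beta law with parameters $k_0/2$ and $(k-k_0)/2$. The bracket has mean zero and variance $(k/2-1)(k-k_0)/(k_0-4)\le Ck$. Hence $|\p_\theta\Pi f|^2\le Ck\theta^{-2}\Pi f^2$, and $\sum'\theta|F'|^2\le C\theta^{-1}\Pi f^2$.

Now (\ref{inv}) and (\ref{v}) give $\sum'\E\,\theta|v'|^2\le C\|f\|^2$. In the original coordinates, $\p_{q_y}v=\p_{\zeta_y}v+(\p_{\zeta_y}U)\p_Ev$. By (\ref{supp}),
\begin{equation}\label{dv}
\E\,\theta\Big(k|\p_Ev|^2+\sum_{y\in\p K}|\p_{q_y}v|^2\Big)\le C\|f\|^2 .
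\end{equation}
This bounds $\sum_y\|\p_{q_y}w\|^2$. For bonds inside $K$ we have $R_{xy}w=p_xv_y-p_yv_x$. For $x\in K$ and $y\notin K$ we have $R_{xy}w=-p_y(v_x+p_x\,p\cdot\p_Ev)$. So (\ref{v}) and (\ref{dv}) bound the sum of $\|D_aw\|^2$ over all bonds.

\emph{Step 4: the flips.} By (\ref{rate}) and (\ref{supp}),
\[
\|D_xw\|^2=2\,\E\,r_xp_x^2v_x^2\le C\,\E\,\theta(1+q_x^6)v_x^2 .
\]
Let $g=q_z^3v_x^2$ with $z\in\Z^d$. Put $d_z=\nabla_z$ for $z\in K$ and $d_z=\p_{q_z}$ for $z\notin K$. For $z\in K$, the identity $\E A_z(p_z\theta g)=0$ reads $(1+2/k)\,\E\,\theta U_zg=\E\,\theta^2d_zg$. For $z\notin K$ we have $\E\,\theta U_zg=T\,\E\,\theta\,d_zg$. In both cases
\[
\E\,\theta U_zq_z^3v_x^2\le C\,\E\,\theta\big(q_z^2v_x^2+|q_z^3v_x\,d_zv_x|\big).
\]
Multiply by $2^{-|z-x|}$ and sum over $z$. By Young's inequality,
\[
\sum_z2^{-|z-x|}U_zq_z^3\ge\frac\lambda2\sum_z2^{-|z-x|}q_z^6-C .
\]
Absorbing the lower powers of $q_z$, we get
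\[
\E\,\theta q_x^6v_x^2\le C\,\E\,\theta\Big(v_x^2+\sum_z|d_zv_x|^2\Big).
\]
The sum over $x$ is bounded by (\ref{v}) and (\ref{dv}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{poinc}]
Let $f\in\mathcal V$, with $w$ and $h$ as in Lemma \ref{shell}. Then
\[
\chi f=Aw+h-\sum_{y\in\p K}D_y^*\xi_y,\qquad\xi_y=\frac{p_y\,\p_{q_y}w}{\sqrt{2r_y}} .
\]
By (\ref{phi}), (\ref{uK}) and the two lemmas,
\[
|\phi(\chi f)|\le C\big(n^{d/2}+\|u_K\|\big)\|f\|=o(n^{d/2+1})\,\|f\| .
\]
So there is $u\in L^2(\mathcal F_n)$ that satisfies (iii) and $\la u,f\ra=\phi(\chi f)$ for all $f\in\mathcal V$.

Since $\chi D_a^*\xi=D_a^*(\chi\xi)$ for $a\subset K$, we get (i). For (ii), let $w\in C_c^\infty(\R^{2B_l})$ and write
\[
\chi Aw=A(\chi w)-\sum_{y\in\p K}p_y\,w\,\p_{q_y}\chi .
\]
In (\ref{phi}), the indices $a\subset K$ give $\ep\sum\la D_au,D_aw\ra$. There are $O(n^{d-1})$ other terms, containing $wD_a\chi$ or $w\,\p_{q_y}\chi$. By (\ref{supp}), their squared norms add up to at most $C\|w\|^2/k$. They therefore contribute at most $C\|w\|$.
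\end{proof}

\section{A trace estimate}

We prove Lemma \ref{trace}. The projections on Hermite polynomials of a given total degree commute with the $R_i$. We may therefore assume that $f$ is a polynomial, and also that $\E f=0$.

Let $\varrho=|P|$, and let $f_0(p,\varrho)$ be the average of $f$ over the directions of $P$. Put
\[
R=\sum_i\frac{P_i}\varrho R_i=p\,\p_\varrho-\varrho\,\p_p .
\]
Then $\|Rf_0\|\le\sum_i\|R_if\|$. Integrating by parts in $\varrho$, with the weight $\varrho^2e^{-\varrho^2/2T}$, we obtain
\[
\p_p\bar f=\E\Big[\Big(\frac\varrho T-\frac1\varrho\Big)\frac{pf_0}\varrho-\frac{Rf_0}\varrho\ \Big|\ p\Big].
\]
In three dimensions $1/\varrho$ is square integrable. Hence $\|\p_p\bar f\|\le C(\|pf_0/\varrho\|+\|Rf_0\|)$.

Use polar coordinates in the half plane $(p,\varrho)$, with angle $\vartheta\in[0,\pi]$. Then $R=\p_\vartheta$, $p/\varrho=\cot\vartheta$, and the angular weight is $\sin^2\vartheta$. Since $\cos^2\vartheta=\p_\vartheta(\sin\vartheta\cos\vartheta)+\sin^2\vartheta$,
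\[
\|pf_0/\varrho\|^2\le2\,\|pf_0/\varrho\|\,\|Rf_0\|+\|f_0\|^2 .
\]
Thus $\|\p_p\bar f\|\le C(\sum_i\|R_if\|+\|f\|)$. Finally, exchange $p$ and $P_1$ and use (\ref{circle}):
\[
\|\bar f\|\le\|\bar f(p)-\bar f(P_1)\|\le2\|f-\bar f\|+2\|R_1f\| .
\]
Together with $\|f\|\le\|f-\bar f\|+\|\bar f\|$, this proves the lemma.\qed

\end{document}
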